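\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\ii}{{\rm i}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title[Undecidability of small data global existence]
{Undecidability of small data global existence for systems of semi-linear wave equations in $3$D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no algorithm decides whether a system of wave equations in three space dimensions, with quadratic derivative nonlinearity and integer coefficients, has global solutions for all small data. The weak null condition is undecidable as well. For real coefficients there is no algebraic criterion: an explicit system of $25$ equations, depending on a parameter $\lambda$, has small data global existence if and only if $\lambda$ is badly approximable, and with more equations every $F_\sigma$ set of parameters occurs. The lifespan of small solutions can be finite and yet exceed any prescribed function of the size of data. The proofs rest on a two-sided estimate of the lifespan in terms of the least solution to a Diophantine inequality.
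\end{abstract}

\maketitle

\section{Introduction}
Our subject is the Cauchy problem in three space dimensions for the general system of wave equations with quadratic derivative nonlinearity
\begin{equation}\label{eq}
\begin{cases}
\displaystyle
\Box u_j=F_j(\partial u):=\sum_{k,l=1}^N\sum_{\alpha,\beta=0}^3
c_j^{kl,\alpha\beta}(\partial_\alpha u_k)(\partial_\beta u_l),\quad j=1,\dots,N,\\
u(0)=f,\quad \partial_tu(0)=g.
\end{cases}
\end{equation}
We write $\Box=\partial_t^2-\Delta$ and $\partial_0=\partial_t$. The coefficients are real constants, so the nonlinearities $F$ form a finite-dimensional vector space ${\mathcal Q}_N$. Data always belong to $C_0^\infty(\R^3;\R^N)$, and $T(f,g)$ is the lifespan of the smooth solution. We say that $F$ has {\it small data global existence} (SDGE) if, for every $(f,g)$, we have $T(\ve f,\ve g)=\infty$ for all sufficiently small $\ve>0$.

H\"ormander's asymptotic system \cite{Ho} for (\ref{eq}) is the family of ordinary differential equations
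\begin{equation}\label{as}
\frac{dY}{ds}=\frac12F(\hat\omega\otimes Y),\qquad
\hat\omega=(1,-\omega),\quad\omega\in S^2,
\end{equation}
in which $Y$ stands for $r\partial_tu$ on an outgoing ray, $r=|x|$, and $s=\log r$. The {\it null condition} says that the right-hand side of (\ref{as}) vanishes identically. The classical results are due to John and Klainerman \cite{JK}, Christodoulou \cite{Ch}, and Klainerman \cite{Kl86}.

\begin{theorem}\label{classical}
For all $F$ and $(f,g)$ we have $\liminf_{\ve\to0}\ve\log T(\ve f,\ve g)>0$. The null condition implies SDGE.
\end{theorem}

SDGE fails for $\Box u=(\partial_tu)^2$ by a theorem of John \cite{Jo}, but the null condition is not necessary for it. Lindblad and Rodnianski \cite{LR03} therefore introduced the {\it weak null condition}. Following Keir \cite{Ke19}, we take it to mean that, for some constant $C$, all solutions to (\ref{as}) exist for $s\geq0$ and satisfy
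\begin{equation}\label{wnc}
|Y(s)|\leq C|Y(0)|e^{C|Y(0)|s}.
\end{equation}
By homogeneity, it makes no difference whether $Y(0)$ is required to be small. Global existence has since been proved under a number of structural hypotheses of this kind, by Alinhac \cite{Al}, by Katayama, Matoba and Sunagawa \cite{KMS}, and by Keir for hierarchical systems \cite{Ke18} and for bounded, stable asymptotic systems \cite{Ke19}. Quasi-linear examples include the Einstein equations \cite{LR10} and the two-component systems of Hidano and Yokoyama \cite{HY} and Hidano and Zha \cite{HZ}. Kadar \cite{Ka} showed that the weak null condition is insufficient when undifferentiated unknowns are allowed in the nonlinearity.

Behind these works lies a classification problem: to tell from the coefficients of $F$ whether SDGE holds. See \cite{Ka} on the search for such criteria, and \cite{KMS}, where it is pointed out that even the weak null condition is hard to check. We show that this problem has no algorithmic solution and no algebraic solution.

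\begin{theorem}\label{undec}
$({\rm i})$ There exist $N$ and $F^0,F^1\in{\mathcal Q}_N$ with integer coefficients such that
\[
\{e\in\N: F^0+eF^1\mbox{ has SDGE}\}
\]
is $\Sigma^0_2$-complete and coincides with the set of $e$ for which $F^0+eF^1$ satisfies the weak null condition. In particular, both properties are undecidable.

$({\rm ii})$ For some $N$, it is also undecidable whether, for a given $F\in{\mathcal Q}_N$ with integer coefficients, all solutions to $(\ref{as})$ exist for $s\geq0$.
\end{theorem}

Part (ii) covers the version of the weak null condition without a growth requirement, as stated in \cite{LR10}. By part (i), neither the systems with SDGE nor those without it can be listed by a computer program. The proof also gives a system with integer coefficients which has SDGE if and only if there are finitely many twin primes, and another which has SDGE if and only if ZFC is consistent.

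For real coefficients the obstruction can be stated without reference to computability. Recall that $\lambda\in\R$ is {\it badly approximable} if $\liminf_{q\to\infty}q\dist(q\lambda,\Z)>0$, where $q$ runs over the integers.

\begin{theorem}\label{alg}
$({\rm i})$ There are explicit $F^0,F^1\in{\mathcal Q}_{25}$ with integer coefficients such that $F^0+\lambda F^1$ has SDGE if and only if $\lambda$ is badly approximable.

$({\rm ii})$ There exist $N$ and $F^0,F^1,F^2\in{\mathcal Q}_N$ with integer coefficients with the following property. For every $F_\sigma$ set ${\mathcal A}\subset\R$ there is $\tau\in\R$ such that
\[
\{\lambda\in\R: F^0+\lambda F^1+\tau F^2\mbox{ has SDGE}\}={\mathcal A}.
\]
Both statements remain true with the weak null condition in place of SDGE.
\end{theorem}

\begin{remark}
The set of badly approximable numbers and its complement are both uncountable and have empty interior, while a semialgebraic subset of $\R$ with empty interior is finite. Since free wave equations can be appended to a system, it follows that for $N\geq25$ neither the set of $F\in{\mathcal Q}_N$ with SDGE nor its complement is a countable union of semialgebraic sets. Thus no countable list of algebraic sufficient conditions exhausts SDGE, and no countable list of algebraic necessary conditions characterizes it. The same is then true in any class containing ${\mathcal Q}_N$, such as that of quasi-linear systems. For the weak null condition, part (ii) is optimal, because (\ref{wnc}) with a fixed $C$ is a closed condition on $F$.
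\end{remark}

Our third result shows that there is no gap between almost global and global existence. We set
\begin{align*}
D(f,g)&:=\sum_{|a|\leq5}\|\langle x\rangle^4\partial_x^af\|_{L^2}
+\sum_{|a|\leq4}\|\langle x\rangle^4\partial_x^ag\|_{L^2},\\
T_\ve&:=\inf\{T(f,g):D(f,g)\leq\ve\}.
\end{align*}

\begin{theorem}\label{long}
For every nonincreasing function $\Theta:(0,1)\to(0,\infty)$ there is $F\in{\mathcal Q}_{25}$ such that $\Theta(\ve)\leq T_\ve<\infty$ for all sufficiently small $\ve>0$.
\end{theorem}

These theorems come from one construction. Let $P=(P_1,\dots,P_n):\R^m\to\R^n$ be a real polynomial map of degree at most two, and put
\[
N:=7m+2n+9,\qquad M:=200m.
\]
For $\mu=(\rho,\theta,\nu_0,\dots,\nu_m,\sigma_0,\dots,\sigma_n)\in\R^{m+n+4}$, write $\nu=(\nu_1,\dots,\nu_m)$ and define the quadratic forms $R=(R_0,\dots,R_{n+2})$ by
\begin{equation}\label{R}
\begin{aligned}
R_0&=\rho\nu_0-\theta\sigma_0,&\qquad
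R_l&=\rho^2P_l(\nu/\rho)-\theta\sigma_l\quad(1\leq l\leq n),\\
R_{n+1}&=\rho^2-\nu_0\nu_1,& R_{n+2}&=\rho\theta.
\end{aligned}
\end{equation}
Let $X=(\mu,\xi,\eta,\zeta,y,A)$, where $\xi,\eta,\zeta\in{\mathbb C}^m$, $y\in\R^{n+3}$ and $A\in\R$. We regard $X$ as a point of $\R^{N-1}$, and we abbreviate as $X'=B(X)$ the homogeneous quadratic system
\begin{equation}\label{ode}
\begin{cases}
\mu'=0,\qquad \xi_j'=\ii\rho\xi_j,\qquad \eta_j'=\ii(\nu_j-\re\xi_j)\eta_j,\\
\zeta_j'=\rho\eta_j-\rho^2,\qquad y'=R(\mu),\qquad
A'=M\rho^2-|\zeta|^2-|y|^2,
\end{cases}
\end{equation}
where $j=1,\dots,m$. Our wave system for $u=(v,w)\in\R^{N-1}\times\R$ is
\begin{equation}\label{sys}
\begin{cases}
\Box v=2B(\partial_tv),\\
\Box w=2(\partial_tv_A)(\partial_tw)+(\partial_tw)^2-|\nabla w|^2,
\end{cases}
\end{equation}
where $v_A$ is the last component of $v$. Its coefficients are affine functions, defined over $\Z$, of the coefficients of $P$. For $G\geq1$ we put
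\begin{equation}\label{H}
H(G):=\inf\{|k|:k\in\Z^m,\ |k_1|\geq G,\ |P(k)|\leq1/G\},\qquad\inf\emptyset:=\infty.
\end{equation}
The function $H$ is nondecreasing, and $H(G)\geq G$.

\begin{theorem}\label{main}
There are constants $c,C>0$, depending on $P$, such that the system $(\ref{sys})$ satisfies
\begin{equation}\label{life}
c\,\ve^{-2}H(c/\ve)^2\leq\log T_\ve\leq C\ve^{-2}H(C/\ve)^2,\qquad0<\ve<c.
\end{equation}
Moreover, the following are equivalent.
\begin{enumerate}
\item[(a)] $H(G)=\infty$ for some $G$.
\item[(b)] The system satisfies the weak null condition.
\item[(c)] $T_\ve=\infty$ for some $\ve>0$.
\item[(d)] The system has SDGE.
\end{enumerate}
If they fail, then $T(f,g)<\infty$ on a dense open subset of the Fr\'echet space of smooth data supported in the closed unit ball.
\end{theorem}

Because (c) and (d) are equivalent, our results also hold if smallness is measured by a norm, as in \cite{HZ}. Because (b) and (d) are equivalent, they are independent of whether the weak null condition implies SDGE in general. We have not tried to minimize $N$, and the classification problem for a small number of unknowns is not addressed here.

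The closest earlier results concern ordinary differential equations. Arnold \cite{Ar} proved that Lyapunov stability is algebraically unsolvable. Korda \cite{Ko} has recently proved that it is undecidable for polynomial vector fields, and Shevchenko, Liu and Liu \cite{SLL} have done the same for asymptotic stability of homogeneous fields of odd degree. Tao \cite{Ta} simulated Turing machines by potential wells and nonlinear wave equations, and Huynh \cite{Hu} constructed a smooth vector field with undecidable blow-up; in these two works the undecidable question concerns a given orbit. The transfer of Diophantine problems to analysis goes back to Richardson \cite{Ri}.

In our problem all small data are admissible, so no constraint can be imposed initially. Also, (\ref{as}) is invariant under $Y(s)\mapsto-Y(-s)$, which rules out asymptotic stability. We let the data propose a vector $k\approx\nu/\rho$, and we let the flow test it. The variable $y$ drifts unless $R(\mu)=0$. The variable $\zeta_j$ drifts unless $\eta_j$ has mean value $\rho$, and this requires the resonance $\nu_j/\rho\in\Z$. The variable $A$ increases only while $y$ and $\zeta$ are small. As a result, $A$ can gain about $G$ times the size of the data precisely when there is a vector $k$ as in (\ref{H}). Finally, $A$ is the exponent of growth of $rw$ along rays, and the null form in (\ref{sys}) converts growth into blow-up, as in Nirenberg's example \cite{Kl80}. Rapid growth in triangular systems was exhibited by Keir \cite{Ke18}, and Kadar \cite{Ka} used an additional equation to turn growth into breakdown.

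Section 2 collects the tools. The asymptotic system is analyzed in Section 3, and $v$ is estimated in Section 4. Sections 5 and 6 give the two bounds in (\ref{life}). The theorems are deduced in Section 7.

\section{Preliminaries}
Let $\Gamma$ be the family of operators $\partial_\alpha$, $\Omega_{jk}=x_j\partial_k-x_k\partial_j$, $L_j=x_j\partial_t+t\partial_j$ and $L_0=t\partial_t+x\cdot\nabla$. We write
\[
\|\phi(t)\|_{(\kappa)}:=\sum_{|a|\leq\kappa}\|\Gamma^a\phi(t)\|_{L^2(\R^3)},
\qquad\ell=\ell(t):=\log(e+t).
\]
The commutator of a member of $\Gamma$ with $\Box$ is a constant multiple of $\Box$, and its commutator with $\partial_\alpha$ is a constant linear combination of the $\partial_\beta$. Hence $\|\partial\phi\|_{(\kappa)}$ is equivalent to $\sum_{|a|\leq\kappa}\|\partial\Gamma^a\phi\|_{L^2}$. In the next two lemmas, functions are smooth, complex-valued, and compactly supported on bounded time intervals.

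\begin{lemma}\label{KS}
We have
\begin{align}
&(1+t+r)(1+|t-r|)^{1/2}|\phi(t,x)|\leq C\|\phi(t)\|_{(2)},\label{ks1}\\
&(1+t+r)^{1/2}|\phi(t,x)|\leq C\|\partial\phi(t)\|_{(2)},\label{ks2}\\
&\|(\phi\psi)(t)\|_{(4)}\leq C(1+t)^{-1}\|\phi(t)\|_{(4)}\|\psi(t)\|_{(4)}.\label{ks3}
\end{align}
\end{lemma}

The first is Klainerman's inequality \cite[Proposition 6.5.1]{Ho}. To get (\ref{ks2}), apply it to $\nabla\phi$ and integrate radially from $r$ to $\infty$. To get (\ref{ks3}), apply it to the factor which carries at most two operators.

The next lemma requires only a one-sided sharp bound for the coefficient $h$.

\begin{lemma}\label{energy}
Let $\Box\phi=2h\partial_t\phi+\psi$ for $0\leq t<T$. Suppose that $0\leq\gamma\leq1$, $p\geq0$, $\|\partial\phi(0)\|_{(4)}\leq K\ve$, and
\[
\re h\leq\frac{\gamma}{1+t},\qquad\|h(t)\|_{(4)}\leq K\ell^p,\qquad
\|\psi(t)\|_{(4)}\leq\frac{K\ve\ell^p}{1+t}.
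\]
Then $\|\partial\phi(t)\|_{(4)}\leq C\ve(1+t)^{2\gamma}\ell^{5(p+1)}$ for $0\leq t<T$, with $C=C(K,p)$.
\end{lemma}

\begin{proof}
Put $E_\kappa(t)=\sum_{|a|\leq\kappa}\|\partial\Gamma^a\phi(t)\|_{L^2}$ and $E_{-1}=0$. For $|a|\leq\kappa\leq4$ we have $\Box\Gamma^a\phi=2h\partial_t\Gamma^a\phi+\psi_a$, where
\[
|\psi_a|\leq C\sum_{|b|\leq\kappa}|\Gamma^b\psi|
+C\sum_{\substack{|b|+|d|\leq\kappa\\|d|\leq\kappa-1}}|\Gamma^bh||\partial\Gamma^d\phi|.
\]
We apply (\ref{ks1}) to $\Gamma^bh$ if $|b|\leq2$. If $|b|\geq3$, then $|d|+2\leq\kappa-1$, and we apply it to $\partial\Gamma^d\phi$. This gives
$\|\psi_a\|_{L^2}\leq C(1+t)^{-1}\ell^p(\ve+E_{\kappa-1})$.
By the energy identity,
\[
\frac12\frac{d}{dt}\|\partial\Gamma^a\phi\|_{L^2}^2
\leq\frac{2\gamma}{1+t}\|\partial\Gamma^a\phi\|_{L^2}^2
+\|\psi_a\|_{L^2}\|\partial\Gamma^a\phi\|_{L^2}.
\]
Therefore
\[
\frac{E_\kappa(t)}{(1+t)^{2\gamma}}\leq C\ve
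+C\int_0^t\frac{\ell(t')^p}{1+t'}\Bigl(\ve+\frac{E_{\kappa-1}(t')}{(1+t')^{2\gamma}}\Bigr)dt'.
\]
By induction on $\kappa$, the left-hand side is at most $C\ve\ell^{(\kappa+1)(p+1)}$.
\end{proof}

The resonance in (\ref{ode}) is governed by the numbers
\[
J(k):=\frac1{2\pi}\int_{-\pi}^\pi e^{\ii k(\varphi-\sin\varphi)}d\varphi,\qquad k\in\Z.
\]

\begin{lemma}\label{bessel}
For $k\in\Z$ and $\vartheta\in\R$, we have $J(k)\geq0.44\max\{1,|k|\}^{-1/3}$ and
\begin{equation}\label{osc}
\biggl|\int_0^\vartheta\Bigl(\frac{e^{\ii k(\varphi-\sin\varphi)}}{J(k)}-1\Bigr)d\varphi\biggr|\leq14.
\end{equation}
\end{lemma}

\begin{proof}
The case $k=0$ is trivial, and by conjugation we may suppose $k\geq1$. Then $J(k)$ is the value $J_k(k)$ of the Bessel function. Since $k^{1/3}J_k(k)$ increases with $k$ \cite[Section 8.54]{Wa} and $J_1(1)>0.44$, the first assertion follows.

The integral in (\ref{osc}) is $2\pi$-periodic in $\vartheta$ and its modulus is even, so let $0\leq\vartheta\leq\pi$. Put $\vartheta_0=2k^{-1/3}$. The derivative $k(1-\cos\varphi)$ of the phase increases on $[0,\pi]$ and is at least $2k\varphi^2/\pi^2$ there. Estimating trivially for $\varphi\leq\vartheta_0$ and integrating by parts for $\varphi\geq\vartheta_0$, we obtain
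\[
\biggl|\int_0^\vartheta e^{\ii k(\varphi-\sin\varphi)}d\varphi\biggr|
\leq\vartheta_0+\frac2{k(1-\cos\vartheta_0)}\leq4.5\,k^{-1/3}.
\]
Now (\ref{osc}) follows from $4.5/0.44+\pi<14$.
\end{proof}

We use the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Ma} in the following form. The degree is reduced to two by introducing a new unknown for each product.

\begin{lemma}\label{dprm}
For every recursively enumerable set ${\mathcal R}\subset\Z^d$, there is a polynomial map $P:\R^m\to\R^n$, $m\geq d$, with integer coefficients and degree at most two, such that
${\mathcal R}=\{(k_1,\dots,k_d):k\in\Z^m,\ P(k)=0\}$.
\end{lemma}

\section{Bounds for the asymptotic system}
From now on constants may depend on $P$. In Sections 3--6, $p$ denotes a fixed exponent whose value may differ from one estimate to another. The asymptotic system of (\ref{sys}) is
\begin{equation}\label{fullode}
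X'=B(X),\qquad W'=AW.
\end{equation}
If $X(s)$ solves (\ref{ode}), then so does $\ve X(\ve s)$. We have
\begin{equation}\label{explicit}
\xi_j(s)=\xi_j(0)e^{\ii\rho s},\qquad
\eta_j(s)=\eta_j(0)\exp\Bigl(\ii\nu_js-\ii\int_0^s\re\xi_j(s')ds'\Bigr),
\end{equation}
and $\zeta$, $y$, $A$ are then found by integration. Thus the flow $\Phi_s$ of (\ref{ode}) is defined for all $s\in\R$. The phases in (\ref{explicit}) are real, so $\Phi_s$ and its differential grow at most polynomially in $s$ on the unit ball. By scaling,
\begin{equation}\label{flow}
|\Phi_s(X)|\leq C|X|(1+|s||X|)^p,\qquad|d\Phi_s(X)|\leq C(1+|s||X|)^p.
\end{equation}
Approximate solutions therefore stay close to exact ones.

\begin{lemma}\label{shadow}
Let $0\leq s_0\leq s_1$, and suppose that on $[s_0,s_1]$
\[
|V(s)|\leq K(1+s)^p,\qquad|V'(s)-B(V(s))|\leq\delta(1+s)^pe^{-s/2}.
\]
Then $|V(s)-\Phi_{s-s_1}(V(s_1))|\leq C\delta$ on $[s_0,s_1]$, with $C=C(K,p)$.
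\end{lemma}

\begin{proof}
We differentiate $\Phi_{s-s'}(V(s'))$ in $s'$ and use $B\circ\Phi_s=d\Phi_s\cdot B$ to get
\[
\Phi_{s-s_1}(V(s_1))-V(s)=\int_s^{s_1}d\Phi_{s-s'}(V(s'))\bigl(V'(s')-B(V(s'))\bigr)ds'.
\]
By (\ref{flow}), the integrand is bounded by $C\delta e^{-s'/2}$ times a fixed power of $1+s'$.
\end{proof}

\begin{lemma}\label{drift}
For a solution to $(\ref{ode})$ with $\rho\neq0$ and for $S\geq4\pi/|\rho|$, we have
\[
\int_0^S(|y|^2+|\zeta|^2)ds\geq
\frac{S^3}{24}\Bigl(|R(\mu)|^2+\rho^4\dist(\nu/\rho,\Z^m)^2\Bigr).
\]
\end{lemma}

\begin{proof}
An affine function satisfies $\int_0^S|c_0+c_1s|^2ds\geq|c_1|^2S^3/12$. This takes care of $y$. Put $\tau=2\pi/|\rho|\leq S/2$. By (\ref{explicit}), $\eta_j(s+\tau)=e^{\ii\nu_j\tau}\eta_j(s)$. Hence
\[
\zeta_j(s+\tau)-e^{\ii\nu_j\tau}\zeta_j(s)
\]
is affine in $s$, with slope $-\rho^2(1-e^{\ii\nu_j\tau})$. Integrating its squared modulus over $[0,S/2]$, we find
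\[
\rho^4|1-e^{\ii\nu_j\tau}|^2\frac{S^3}{96}\leq4\int_0^S|\zeta_j|^2ds.
\]
It remains to use $|1-e^{\ii\nu_j\tau}|\geq4\dist(\nu_j/\rho,\Z)$ and to sum over $j$.
\end{proof}

The next two propositions relate the increase of $A$ to the function $H$.

\begin{proposition}\label{upper}
There is $C_1\geq1$ with the following property. Let $X$ solve $(\ref{ode})$, let $\ve>0$, and suppose $|X(0)|\leq\ve$. If $A(S)-A(0)\geq K\ve$ for some $S>0$ and $K\geq C_1$, then
\[
\ve S\geq C_1^{-1}K\,H(K/C_1)^2.
\]
In particular, $H(K/C_1)$ is finite.
\end{proposition}

\begin{proof}
By scaling we may suppose $\ve=1$, so that $|\mu|\leq1$. The equation for $A$ gives
\begin{equation}\label{gain}
M\rho^2S\geq K,\qquad\int_0^S(|y|^2+|\zeta|^2)ds\leq M\rho^2S.
\end{equation}
Thus $\rho\neq0$, and $S\geq4\pi/|\rho|$ if $K\geq4\pi M$. Let $k\in\Z^m$ be a nearest lattice point to $\nu/\rho$. By Lemma \ref{drift} and (\ref{gain}),
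\begin{equation}\label{small}
|R(\mu)|+\rho^2|k-\nu/\rho|\leq\frac{C|\rho|}S\leq\frac{C|\rho|^3}K.
\end{equation}
We read off the consequences from (\ref{R}), taking $K$ large. The bound for $R_{n+2}$ gives $|\theta|\leq C\rho^2/K$. Since $|\sigma_l|\leq1$, the bounds for $R_0,\dots,R_n$ then give
\[
|\nu_0|\leq C|\rho|/K,\qquad|P(\nu/\rho)|\leq C/K.
\]
The bound for $R_{n+1}$ gives $|\nu_0\nu_1|\geq\rho^2/2$, and hence $|\nu_1/\rho|\geq K/C$.

We have $|\nu/\rho|\leq1/|\rho|$ and, by (\ref{small}), $|k-\nu/\rho|\leq C|\rho|/K\leq1$. So $|k|\leq2/|\rho|$. Since $P$ has degree at most two, its differential is bounded by $C/|\rho|$ between $\nu/\rho$ and $k$. It follows that $|P(k)|\leq C/K$ and $|k_1|\geq K/C$, with a new $C$. For $C_1$ large we conclude that $H(K/C_1)\leq2/|\rho|$, and the first inequality of (\ref{gain}) finishes the proof.
\end{proof}

\begin{proposition}\label{lower}
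There is $C_2$ such that, whenever $G\geq1$ and $H(G)<\infty$, the system $(\ref{ode})$ has a solution with $|X(0)|\leq C_2$ and
\[
A(s)\geq1+\frac s{H(G)^2}\qquad\mbox{for }0\leq s\leq GH(G)^2.
\]
\end{proposition}

\begin{proof}
Let $k$ attain the infimum in (\ref{H}). We choose
\begin{gather*}
\rho=\frac1{|k|},\quad\theta=\frac{\rho^2}G,\quad\nu_0=\frac\rho{k_1},\quad
\sigma_0=\frac G{k_1},\quad\sigma_l=GP_l(k)\ \ (1\leq l\leq n),\\
\nu=\xi(0)=\rho k,\quad\eta_j(0)=\frac\rho{J(k_j)},\quad\zeta(0)=0,\quad y(0)=0,\quad A(0)=1.
\end{gather*}
By Lemma \ref{bessel}, every entry has modulus at most $3$. We have $R_0=\dots=R_{n+1}=0$ and $R_{n+2}=\rho^3/G$. Thus $|y(s)|\leq\rho$ for $0\leq s\leq G/\rho^2$. By (\ref{explicit}),
\[
\zeta_j(s)=\rho\int_0^{\rho s}\Bigl(\frac{e^{\ii k_j(\varphi-\sin\varphi)}}{J(k_j)}-1\Bigr)d\varphi,
\]
so $|\zeta|^2\leq196m\rho^2$ for all $s$. Hence $A'\geq(4m-1)\rho^2\geq\rho^2$ on $[0,G/\rho^2]$.
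\end{proof}

\begin{corollary}\label{ab}
Conditions {\rm(a)} and {\rm(b)} of Theorem $\ref{main}$ are equivalent.
\end{corollary}

\begin{proof}
If $H(G)=\infty$, Proposition \ref{upper} gives $A(s)\leq(C_1G+1)|X(0)|$ for all solutions and all $s\geq0$. Together with (\ref{fullode}) and (\ref{flow}), this yields (\ref{wnc}). If $H$ is everywhere finite, take $X$ from Proposition \ref{lower} and $W(0)=1$. At $S=GH(G)^2\geq1$ we have $W(S)\geq e^{GS/2}$, while the initial values are bounded independently of $G$. So (\ref{wnc}) fails.
\end{proof}

All solutions to (\ref{fullode}) are global. For Theorem \ref{undec} (ii) we therefore need a variant, which is not used elsewhere. Let $\tilde X'=\tilde B(\tilde X)$ be the system for $\tilde X=(\mu,\xi,\eta,\zeta,y)$ obtained from (\ref{ode}) by dropping $A$ and replacing $R_{n+1}$ by $0$. Put $Q(\tilde X)=M\rho^2-|\zeta|^2-|y|^2$.

\begin{proposition}\label{complete}
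All solutions to the homogeneous quadratic system
\begin{equation}\label{variant}
U'=\tilde B(U)+AU,\qquad A'=Q(U)
\end{equation}
exist for $s\geq0$ if and only if $P$ has no zero in $\Z^m$.
\end{proposition}

\begin{proof}
Given initial values, let $\tilde X(\tau)$ and $\Lambda(\tau)$ be the global solutions to
\[
\tilde X'=\tilde B(\tilde X),\quad\Lambda''=Q(\tilde X)\Lambda,\qquad
\tilde X(0)=U(0),\quad\Lambda(0)=1,\quad\Lambda'(0)=A(0).
\]
Let $\tau_*\leq\infty$ be the first positive zero of $\Lambda$, and put $s=\int_0^\tau\Lambda^{-1}d\tau'$ for $\tau<\tau_*$. Then $(U,A)=(\Lambda\tilde X,\Lambda')$ solves (\ref{variant}) as a function of $s$.

Suppose that $P$ has no integer zero. We show that $s\to\infty$ as $\tau\to\tau_*$. This is clear if $\tau_*<\infty$, because $\Lambda$ is Lipschitz on $[0,\tau_*]$. Let $\tau_*=\infty$. If $\rho=0$, then $\Lambda$ is concave and grows at most linearly, which suffices. If $\rho\neq0$, then $R(\mu)=0$ and $\nu/\rho\in\Z^m$ cannot both hold, for they imply $\theta=0$ and $P(\nu/\rho)=0$. Lemma \ref{drift}, whose proof does not use the form of $R$, gives $\int_0^\tau Q(\tilde X)d\tau'\to-\infty$. Since $(\Lambda'/\Lambda)'\leq Q(\tilde X)$, the function $\Lambda$ is eventually decreasing, and again $s\to\infty$.

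If $P(k)=0$ with $k\in\Z^m$, take $\rho=1$, $\theta=\nu_0=\sigma_0=\dots=\sigma_n=0$, and the remaining initial values as in Proposition \ref{lower}. Then $Q(\tilde X)\geq1$ and $\Lambda\geq e^\tau$. So $s$ stays bounded while $|U|\to\infty$.
\end{proof}

\section{Energy and decay estimates for $v$}
The equations for $v$ are triangular. In the order of (\ref{ode}), each real or complex component $\phi$ of $v$ solves
\begin{equation}\label{tri}
\Box\phi=2h\partial_t\phi+\psi,\qquad\re h=0,
\end{equation}
where $h$ is linear and $\psi$ is quadratic in the time derivatives of the preceding components. Hence $v$ is global for all data. Let $z$ be the global solution to the linear problem
\begin{equation}\label{z}
\Box z=2(\partial_tv_A)(\partial_tz),\qquad
z(0)=1-e^{-w(0)},\quad\partial_tz(0)=e^{-w(0)}\partial_tw(0).
\end{equation}
The substitution $z=1-e^{-w}$ transforms the last equation of (\ref{sys}) into (\ref{z}). By uniqueness,
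\begin{equation}\label{crit}
T(f,g)=\sup\{T:z<1\mbox{ on }[0,T)\times\R^3\}.
\end{equation}
Linear theory, applied to one equation after another, gives two further facts. The values of $v$ and $z$ at $(t,x)$ depend only on the data in the closed ball of radius $t$ about $x$. On bounded time intervals, $(v,z)$ depends continuously in $C^\infty$ on data supported in a fixed ball.

Put $V_\pm:=\frac12(\partial_t\pm\partial_r)(rv)$ and $\Delta_\omega:=\sum_{j<k}\Omega_{jk}^2$. Then
\begin{equation}\label{transport}
r\partial_tv=V_-+V_+,\qquad
r(\partial_t\pm\partial_r)V_\mp=B(V_-+V_+)+\tfrac12\Delta_\omega v.
\end{equation}

\begin{proposition}\label{decay}
If $D(f,g)\leq\ve\leq1$, then $\|\partial z(0)\|_{(4)}\leq C\ve$, and for all $t\geq0$ we have
\begin{align}
\|\partial v(t)\|_{(4)}&\leq C\ve\ell^p,\label{v1}\\
(1+t+r)(|\partial v|+|\partial^2v|)+|V_-|&\leq C\ve\ell^p(1+|t-r|)^{-1/2},\label{v2}\\
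|V_+|+|\Delta_\omega v|&\leq C\ve\ell^p(1+t+r)^{-1/2}.\label{v3}
\end{align}
\end{proposition}

\begin{proof}
At $t=0$ we express the higher time derivatives by means of the equations. The product and composition estimates in Sobolev spaces then give $\|\partial v(0)\|_{(4)}+\|\partial z(0)\|_{(4)}\leq C\ve$. We apply Lemma \ref{energy} with $\gamma=0$ to the equations (\ref{tri}) in turn. At each step, the hypotheses on $h$ and $\psi$ follow from the preceding steps and (\ref{ks3}). This proves (\ref{v1}).

By (\ref{ks1}) we get the bound for $\partial v$ and $\partial^2v$ in (\ref{v2}), and by (\ref{ks2})
\[
\sum_{|a|\leq2}|\Gamma^av|\leq C\ve\ell^p(1+t+r)^{-1/2}.
\]
Now $2V_\pm=r(\partial_t\pm\partial_r)v\pm v$ and $(t+r)(\partial_t+\partial_r)=L_0+\sum_j(x_j/r)L_j$. The remaining bounds follow.
\end{proof}

\section{Lower bound for the lifespan}
\begin{proposition}\label{exist}
There is $c>0$ such that, if $D(f,g)\leq\ve<c$, then
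\[
T(f,g)\geq T_*:=\exp\bigl(c\,\ve^{-2}H(c/\ve)^2\bigr).
\]
\end{proposition}

\begin{proof}
We first show that, for $c$ small,
\begin{equation}\label{oneside}
\partial_tv_A(t,x)\leq\frac1{8(1+t)},\qquad0\leq t<T_*,\quad x\in\R^3.
\end{equation}
Suppose that the inequality is violated at a point $(t_1,r_1\omega)$ with $t_1\geq0$ and $\omega\in S^2$. Put $q=r_1-t_1$ and $t_0=2(1+|q|)$. If $t_1\leq t_0$, then (\ref{v2}) gives $(1+t_1)|\partial v|\leq C\ve$ at this point, which is impossible for small $\ve$. So $t_1>t_0$.

Consider the ray $(t,(t+q)\omega)$, $t_0\leq t\leq t_1$. On it we have $2\leq1+t/2\leq r\leq3t/2$. We parametrize it by $s=\log r\in[s_0,s_1]$ and denote by $V(s)$ the restriction of $V_-$. By (\ref{transport}), (\ref{v2}) and (\ref{v3}),
\[
|V(s_0)|\leq C\ve,\qquad|V|\leq C\ve(1+s)^p,\qquad
|V'-B(V)|\leq C\ve(1+s)^pe^{-s/2}.
\]
By Lemma \ref{shadow}, the exact solution $X(s)=\Phi_{s-s_1}(V(s_1))$ satisfies $|X(s_0)|\leq C_3\ve$, with $C_3$ independent of the ray. At the end point we have $r\partial_tv_A\geq1/16$ and $|V_+|\leq C\ve$. Hence the last component of $X$ satisfies $A(s_1)-A(s_0)\geq1/32$ for small $\ve$. Proposition \ref{upper}, with $C_3\ve$ in place of $\ve$ and $K=1/(32C_3\ve)$, yields
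\[
\log t_1\geq s_1-s_0\geq\frac{K}{C_1C_3\ve}H(K/C_1)^2\geq\log T_*,
\]
provided that $c$ is small. This proves (\ref{oneside}), also when $T_*=\infty$.

By (\ref{oneside}) and Proposition \ref{decay}, Lemma \ref{energy} applies to (\ref{z}) with $h=\partial_tv_A$, $\psi=0$ and $\gamma=1/8$. Together with (\ref{ks2}) it gives
\[
|z(t,x)|\leq C\ve(1+t)^{-1/4}\ell^p\leq C\ve<1,\qquad0\leq t<T_*.
\]
The proposition follows from (\ref{crit}).
\end{proof}

\section{Upper bound for the lifespan}
We place the data in an arbitrary shell. This freedom will give the density of blow-up.

\begin{proposition}\label{blow}
Let $0<r_1<r_2$ and $\kappa\in\N$. There are $C,\ve_0>0$ with the following property. Suppose that $0<\ve<\ve_0$ and that
\[
S:=8\ve^{-2}H(8/\ve)^2
\]
is finite. Then there are radial data supported in $\{r_1<|x|<r_2\}$, with $\|(f,g)\|_{C^\kappa}\leq C\ve$, such that $z(t,x)>1$ at a point with $|x|-t>r_1$ and $t\leq r_2e^S$.
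\end{proposition}

\begin{proof}
Constants may now depend on $r_1$, $r_2$ and $\kappa$. We take $\ve$ small, so that $S\geq1/\ve$ is large. Proposition \ref{lower} with $G=8/\ve$ gives, after scaling, a solution $X_*$ to (\ref{ode}) such that
\begin{equation}\label{target}
|X_*(0)|\leq C_2\ve,\qquad A_*(s)\geq\ve+8s/S\quad(0\leq s\leq S).
\end{equation}
Put $r_0=(r_1+r_2)/2$, $s=s(t)=\log(1+t/r_0)$ and $T=r_0(e^S-1)$.

\smallskip
\noindent{\bf Step 1. Choice of the data for $v$.}
Fix $\chi\in C_0^\infty((r_1,r_2))$ with $\chi'(r_0)=-1$. For $b\in\R^{N-1}$ with $|b-X_*(0)|\leq\ve$, let $v$ be the radial solution with
\[
v(0)=r^{-1}\chi(r)b,\qquad\partial_tv(0)=-r^{-1}\chi'(r)b.
\]
Proposition \ref{decay} applies with $C\ve$ in place of $\ve$. At $t=0$ we have $V_+=0$ and $V_-=-\chi'b$. Let $V^b(s)$ be the restriction of $V_-$ to the ray $r=t+r_0$, so that $V^b(0)=b$. Since $\Delta_\omega v=0$, the error in (\ref{transport}) is now quadratic in $\ve$:
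\[
|(V^b)'-B(V^b)|\leq C|V_+|(|V_-|+|V_+|)\leq C\ve^2(1+s)^pe^{-s/2}.
\]
By Lemma \ref{shadow}, the continuous map $\Psi(b):=\Phi_{-S}(V^b(S))$ satisfies $|\Psi(b)-b|\leq C\ve^2\leq\ve$. Hence $b\mapsto X_*(0)+b-\Psi(b)$ maps the ball $|b-X_*(0)|\leq\ve$ into itself. Brouwer's theorem gives $b$ with $\Psi(b)=X_*(0)$. We fix this $b$. By Lemma \ref{shadow} again,
\begin{equation}\label{close}
|V^b(s)-X_*(s)|\leq C\ve^2,\qquad0\leq s\leq S.
\end{equation}

\smallskip
\noindent{\bf Step 2. Lower bound for $h:=\partial_tv_A$.}
In the region $r\geq t+r_0$, (\ref{transport}) and (\ref{v2}) give
$|(\partial_t-\partial_r)V_+|\leq C\ve^2\ell^p/r\leq C\ve^2$.
Follow a line $t+r={\rm const.}$ backward from the ray $r=t+r_0$. Within time $r_2$ it reaches $t=0$ or $r-t=r_2$, where $V_+=0$. Thus $|V_+|\leq C\ve^2$ on the ray. By (\ref{target}) and (\ref{close}),
\[
(t+r_0)h(t,t+r_0)\geq\ve/2+8s/S,\qquad0\leq t\leq T.
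\]
Let $p$ be the exponent in (\ref{v2}), and put
\[
\delta=S^{-p-1},\qquad\Sigma=\{(t,r):0\leq t\leq T,\ r_0\leq r-t\leq r_0+\delta\}.
\]
On $\Sigma$ we have $(t+r_0)|\partial_rh|\leq C\ve S^p$. Since $C\ve S^p\delta\leq\ve/2$, we conclude that
\begin{equation}\label{positive}
h(t,r)\geq\frac{8s(t)}{S(t+r_0)}\geq0\qquad\mbox{on }\Sigma.
\end{equation}

\smallskip
\noindent{\bf Step 3. Growth of $z$.}
Fix $\chi_1\in C_0^\infty((0,1))$ with $\chi_1\geq0$ and $\int\chi_1=1$. We choose
\[
w(0)=0,\qquad\partial_tw(0)=2r^{-1}g_0(r),\qquad
g_0(r):=e^{-S}\chi_1\Bigl(\frac{r-r_0}\delta\Bigr).
\]
These data are supported in the shell, and their $C^\kappa$ norm is at most $Ce^{-S}\delta^{-\kappa}\leq C/S\leq C\ve$. The function $z$ has the same data, and it vanishes for $r-t\geq r_0+\delta$. The functions $Z_\pm=\frac12(\partial_t\pm\partial_r)(rz)$ satisfy
\[
(\partial_t\pm\partial_r)Z_\mp=h(Z_-+Z_+),\qquad Z_\pm(0,r)=g_0(r).
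\]
Thus, on $\Sigma$,
\[
Z_\mp(t,r)=g_0(r\mp t)+\int_0^t\bigl[h(Z_-+Z_+)\bigr]\bigl(t',r\mp(t-t')\bigr)dt',
\]
and the integrand vanishes wherever the path lies outside $\Sigma$. By (\ref{positive}), this is a Volterra system on $\Sigma$ with a bounded nonnegative kernel and nonnegative free terms. Successive approximation shows that $Z_\pm\geq0$ on $\Sigma$.

It follows that $(\partial_t+\partial_r)Z_-\geq hZ_-$. Using (\ref{positive}) and $ds=dt/(t+r_0)$, we get
\[
Z_-(t,r)\geq g_0(r-t)\exp\bigl(4s(t)^2/S\bigr)\qquad\mbox{on }\Sigma.
\]
For $T-\delta\leq t\leq T$ we have $s(t)\geq S-1$, so the exponential is at least $e^{3S}$. Put $r_*=T+r_0=r_0e^S$. Since $z(T-\delta,r_*)=0$ and $\partial_t(rz)=Z_-+Z_+$, we obtain
\[
z(T,r_*)\geq\frac{e^{3S}}{r_*}\int_{T-\delta}^Tg_0(r_*-t)dt=\frac{\delta e^S}{r_0}>1.
\]
As $r_*-T=r_0>r_1$, the proof is complete.
\end{proof}

\section{Proof of Theorems \ref{undec}--\ref{main}}
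\begin{proof}[Proof of Theorem $\ref{main}$]
The lower bound in (\ref{life}) is Proposition \ref{exist}. For the upper bound, we use Proposition \ref{blow} with $r_1=1$, $r_2=2$ and $\kappa=5$. Its data satisfy $D(f,g)\leq C_4\ve$, and $T(f,g)\leq2e^S$ by (\ref{crit}). It remains to replace $\ve$ by $\ve/C_4$.

Conditions (a) and (b) are equivalent by Corollary \ref{ab}. Condition (a) implies (c) by (\ref{life}), and (c) clearly implies (d). Suppose now that (a) fails. Let ${\mathcal D}$ be the Fr\'echet space in the statement, and let ${\mathcal O}\subset{\mathcal D}$ be the set of data for which $z>1$ at some point. These data have finite lifespan, and ${\mathcal O}$ is open by continuous dependence.

To see that ${\mathcal O}$ is dense, note that, by dilation, the data supported in balls $\{|x|\leq r_1\}$ with $r_1<1$ are dense in ${\mathcal D}$. To such data we add those of Proposition \ref{blow} with $r_2=1$, which are as small as we please in any given $C^\kappa$ norm. In the region $|x|-t>r_1$, the function $z$ depends on the added data alone. So the sum belongs to ${\mathcal O}$.

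By Baire's theorem, the dense open sets $j{\mathcal O}$, $j=1,2,\dots$, have a common element $(f,g)$. Then $T(f/j,g/j)<\infty$ for every $j$, and (d) fails.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{undec}$]
(i) Let ${\mathcal E}_e$, $e\in\N$, be the standard enumeration of the recursively enumerable subsets of $\N$. The set of $e$ for which ${\mathcal E}_e$ is finite is $\Sigma_2^0$-complete \cite[Chapter IV]{So}. Let $P$ be given by Lemma \ref{dprm} for ${\mathcal R}=\{(j,e):j\in{\mathcal E}_e\}$, and put
\[
P^e(k):=(P(k),k_2-e).
\]
This map takes integer values on $\Z^m$. So for $G>1$, the inequality $|P^e(k)|\leq1/G$ means $P^e(k)=0$. Thus $P^e$ satisfies (a) if and only if ${\mathcal E}_e$ is finite. The nonlinearity of the corresponding system (\ref{sys}) has the form $F^0+eF^1$, and Theorem \ref{main} applies.

The two examples in Section 1 are obtained by taking for ${\mathcal E}_e$ the set of twin primes, and the set of $j$ such that ZFC has a proof of a contradiction of length at most $j$.

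(ii) Let $P$ be given by Lemma \ref{dprm} for a recursively enumerable, nonrecursive set ${\mathcal R}\subset\N$. Write $Y'=B_e(Y)$ for the system (\ref{variant}) built from $(P(k),k_1-e)$. It is the asymptotic system of $\Box u=2B_e(\partial_tu)$. By Proposition \ref{complete}, all its solutions are global if and only if $e\notin{\mathcal R}$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{alg}$]
(i) Take $m=2$, $n=1$ and
\begin{equation}\label{bad}
P(k)=k_1(\lambda k_1-k_2).
\end{equation}
Then $N=25$, and (a) says exactly that $\lambda$ is badly approximable.

(ii) We store the set ${\mathcal A}$ in the decimal digits of $\tau$. Fix a computable injection $\iota:\Z^3\to\{1,2,\dots\}$. Let ${\mathcal R}$ be the set of $(j,p,q,p',q')\in\Z^5$ such that, with $i=\iota(j,p,q)$,
\[
j\geq1,\qquad q\geq1,\qquad q'\geq10^{i+1},\qquad\dist(10^{i-1}p'/q',\Z)>1/20.
\]
This set is recursive. With $P$ from Lemma \ref{dprm}, put
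\[
P^{\lambda,\tau}(k):=(P(k),\ \lambda k_3-k_2,\ \tau k_5-k_4).
\]
The corresponding nonlinearity has the form $F^0+\lambda F^1+\tau F^2$.

Given ${\mathcal A}$, write $\R\setminus{\mathcal A}=\bigcap_{j\geq1}U_j$ with open sets $U_1\supset U_2\supset\cdots$, and put
\[
I:=\Bigl\{\iota(j,p,q):j,q\geq1,\ \Bigl[\frac{p-1}q,\frac{p+1}q\Bigr]\subset U_j\Bigr\},
\qquad\tau:=\sum_{i\in I}10^{-i}.
\]
The fractional part of $10^{i-1}\tau$ lies in $[1/10,1/9]$ if $i\in I$, and in $[0,1/90]$ otherwise. Hence, whenever $q'\geq10^{i+1}$ and $|\tau q'-p'|\leq1$,
\begin{equation}\label{digit}
i\in I\quad\Longleftrightarrow\quad\dist(10^{i-1}p'/q',\Z)>1/20.
\end{equation}

Suppose that (a) fails for $P^{\lambda,\tau}$. For every $G>1$ there is then an element of ${\mathcal R}$ with $j\geq G$, $|\lambda q-p|\leq1$ and $|\tau q'-p'|\leq1$. By (\ref{digit}), $\iota(j,p,q)\in I$, and so $\lambda\in U_j$. As $G$ is arbitrary, $\lambda\notin{\mathcal A}$.

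Conversely, let $\lambda\notin{\mathcal A}$ and $G\geq1$, and fix an integer $j\geq G$. By Dirichlet's theorem there are arbitrarily large $q$ such that $|\lambda q-p|\leq1/(2G)$ for some $p$. Since $\lambda\in U_j$, we have $i=\iota(j,p,q)\in I$ if $q$ is large. In the same way we choose $q'\geq10^{i+1}$ and $p'$ with $|\tau q'-p'|\leq1/(2G)$. By (\ref{digit}), $(j,p,q,p',q')\in{\mathcal R}$, and hence $H(G)<\infty$.

Thus (a) holds if and only if $\lambda\in{\mathcal A}$, and Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{long}$]
Choose integers $1\leq i_1<i_2<\cdots$ with $i_j\geq\Theta((j+2)^{-2})$. Let $\lambda$ be the continued fraction $[0;a_1,a_2,\dots]$ in which $a_{i_j+1}=j$ and all other partial quotients are $1$. We take $P$ as in (\ref{bad}). The convergents $p_i/q_i$ satisfy $q_i\geq i$ and
\[
\frac1{a_{i+1}+2}<q_i|\lambda q_i-p_i|<\frac1{a_{i+1}},
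\]
and every reduced fraction $p/q$ with $q|\lambda q-p|<1/2$ is a convergent \cite{Kh}. In particular $H$ is everywhere finite, so $T_\ve<\infty$ for all $\ve$.

Let $G>3$, and let $k$ be as in (\ref{H}). Then $k_2/k_1=p_i/q_i$ for some $i$, with $q_i\leq|k_1|$ and $a_{i+1}>G-2>1$. Hence $i=i_j$ for some $j>G-2$, and $|k|\geq i_j\geq\Theta(G^{-2})$. For small $\ve$ we have $(c/\ve)^{-2}\leq\ve$, and (\ref{life}) gives
\[
T_\ve\geq H(c/\ve)\geq\Theta(\ve).\qedhere
\]
\end{proof}

\end{document}
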